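# Erdős's central limit conjecture for trigonometric sums with small gaps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Erdős's conjecture that $\sum_{k\le N}\cos(2\pi\lfloor e^{k^\alpha}\rfloor x)$ satisfies the central limit theorem for every $\alpha>0$. The proof also covers sequences growing as slowly as $\lfloor k^{\log\log\log k}\rfloor$, and any function of bounded variation in place of the cosine. We further show that almost every dilate of such a sequence has Poissonian correlations of all orders modulo one. The main tool is an analogue of the $S$-unit theorem for smooth sequences of superpolynomial growth.

## 1. Introduction

### Previous results

Salem and Zygmund [SZ] proved that
$$\sqrt{2/N}\,\sum_{k\le N}\cos(2\pi n_kx)\ \longrightarrow\ \mathcal N(0,1)\tag{1}$$
in distribution on $[0,1]$ whenever $n_{k+1}/n_k\ge q>1$. In 1962 Erdős [E] weakened the hypothesis to $n_{k+1}/n_k\ge1+c_k/\sqrt k$ with $c_k\to\infty$, and showed that this gap condition is best possible. His theorem covers $n_k=\lfloor e^{k^\alpha}\rfloor$ for $\alpha>1/2$. He conjectured that (1) holds for this sequence for every $\alpha>0$.

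Murai [M] proved the conjecture for $\alpha>4/9$. To my knowledge this is the best previous range. Slower sequences satisfying a central limit theorem have come from two sources:

- Randomisation: Kaufman [K] treats almost every value of a parameter, and Berkes [Be] and Fukuyama [Fu] use random constructions.
- Finitely generated multiplicative semigroups, where the $S$-unit theorem applies (Philipp [Ph], Fukuyama and Petit [FP]).

See [ABT] for a survey.

Cohen and Conze [CC] developed the second approach for commuting endomorphisms of compact groups. Their key idea is that a finiteness theorem for nondegenerate linear relations among the frequencies can replace any gap condition. It controls all moments for trigonometric polynomials, and approximation does the rest. We follow this plan. Erdős's sequence has no multiplicative structure, so the main work is to prove a substitute for the $S$-unit theorem.

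### New results

Put $\log_0t=t$ and $\log_{j+1}t=\log(\log_jt)$. Consider a finite sum
$$\phi(t)=\sum_\mu c_\mu M_\mu(t),\qquad M_\mu(t)=\prod_{j=0}^m(\log_jt)^{\alpha_{\mu j}},$$
with nonzero real coefficients and distinct real exponent vectors. We assume throughout that
$$\phi(t)/\log t\to+\infty,\qquad \phi(t)/t\to0,\tag{2}$$
and we put $F=e^\phi$. A real sequence $(n_k)$ is **admissible** if $n_k=F(k)+O(k^B)$ for large $k$, for some such $F$ and some $B\ge0$. Examples are
$$\lfloor e^{ck^\alpha}\rfloor\ \ (c>0,\ 0<\alpha<1),\qquad \lfloor e^{(\log k)^\beta}\rfloor\ \ (\beta>1),\qquad\lfloor k^{\log\log\log k}\rfloor .$$

**Theorem 1.** *Let $(n_k)$ be an admissible sequence of positive integers, and let $\theta_k\in\mathbb R$. Let $f$ be real and $1$-periodic, of bounded variation and mean zero. Put $S_N(x)=\sum_{k\le N}f(n_kx+\theta_k)$, and let $U_1,U_2,\dots$ be independent and uniform on $[0,1]$. For every integer $r\ge2$ and every $\varepsilon>0$,*
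$$\int_0^1S_N(x)^r\,dx=\mathbb E\Big(\sum_{k\le N}f(U_k)\Big)^r+O\big(N^{r/2-1/3+\varepsilon}\big).$$
*Consequently $N^{-1/2}S_N\to\mathcal N(0,\|f\|_2^2)$ in distribution.*

Since $\alpha\ge1$ is covered by [SZ], **this proves Erdős's conjecture for all $\alpha>0$.**

Neither condition in (2) can be dropped from Theorem 1. For $n_k=k^d$, the cosine sum exceeds $N/2$ on an interval of length $\gg N^{-d}$, so its normalised even moments of order $r>2d$ diverge. For $n_k=2^k-1$, the Erdős–Fortet example (see [ABT]) has a non-Gaussian limit.

For the second result, let $\ell\ge2$ and let $\psi$ be a compactly supported function on $\mathbb R^{\ell-1}$. Define
$$R_N(\psi,x)=\frac1N\sum_{\substack{k_1,\dots,k_\ell\le N\\ \text{distinct}}}\ \sum_{v\in\mathbb Z^{\ell-1}}\psi\Big(N\big(x(n_{k_i}-n_{k_{i+1}})+v_i\big)_{1\le i<\ell}\Big).$$

**Theorem 2.** *Let $(n_k)$ be admissible. For almost every real $x$, we have $R_N(1_{\mathcal Q},x)\to\operatorname{vol}\mathcal Q$ for every $\ell\ge2$ and every bounded box $\mathcal Q\subset\mathbb R^{\ell-1}$.*

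By the standard argument of [KR, Appendix A], the normalised gaps of $(n_kx\bmod1)$ then have the exponential limit distribution.

The conclusion of Theorem 2 was known for lacunary $n_k$ [RZ, CY]. For $n_k=k^d$, Lutsko, Rome and Technau [LRT] recently obtained the $\ell$-point correlation when $d>(2\ell)^{4\ell}$, which gives finitely many orders for each sequence. All orders are also known for $e^{xa_k}$, where the random parameter is in the exponent [ABTY], and for the slowly growing sequences $x(\log k)^A$ with $A>1$ [LT].

Both theorems follow from the next one, in which $t_0$ is a large integer depending on $\phi$.

**Theorem 3.** *Let $r,A\ge1$ and $\varepsilon>0$. There is $\lambda$ such that the following holds for all $N\ge\lambda$ and all real $b\ne0$. There are at most $N^\varepsilon$ integer tuples $k\in[t_0,N]^r$ for which some integers $a_0,\dots,a_r\in[-N^A,N^A]$ satisfy*
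$$\Big|a_0b+\sum_{i=1}^ra_iF(k_i)\Big|\le N^{-\lambda}|b|$$
*and*
$$N^{-A}|b|\le\Big|\sum_{i\in I}a_iF(k_i)\Big|\le N^A|b|\qquad\text{for all nonempty }I\subset\{1,\dots,r\}.$$

Section 2 shows that too many solutions would force an approximate identity along an algebraic arc. Section 3 excludes exact identities, and Section 4 passes from approximate identities to exact ones. Sections 5–7 deduce Theorems 1 and 2.

Section 2 adapts the method of Bombieri–Pila [BP] and Pila–Wilkie [PW]. Habegger [Hab] counted rational points near sets definable in polynomially bounded structures. We need a different statement, uniform in families and valid for the unrestricted exponential. Harrison [Har] has applied o-minimal counting to exact additive relations among irrational powers.

### Elementary properties of $\phi$

The real linear combinations of monomials $\prod_j(\log_jt)^{\alpha_j}$ form a ring closed under differentiation. The ratio of two distinct monomials tends to $0$ or $\infty$, so every nonzero element is asymptotic to its leading term. By (2) and l'Hôpital's rule, $t\phi'(t)\to+\infty$ and $\phi'(t)\to0$. In particular, $1/\phi'$ is not affine.

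Put $h=\phi''/\phi'^2=-(1/\phi')'$. Then $h'\phi'^3$ is a nonzero element of the ring. We may therefore fix $t_0$ and $C_0$ so that
$$2\le\log_jt\le t\ \ (0\le j\le m),\qquad 1/t\le\phi'(t)\le1,\qquad|h'(t)|\ge t^{-C_0}\qquad(t\ge t_0).\tag{3}$$

We use the maximum norm on $\mathbb R^n$, and write $e(x)=e^{2\pi ix}$.

## 2. Many integer points force an algebraic arc

"Definable" means definable with real parameters in $\mathbb R_{\exp}$, which is o-minimal by Wilkie's theorem [W]. We use three standard facts. The first two are in [vdD], and the third is in [PW, §5].

* **(O1)** The members of a definable family have boundedly many connected components.
* **(O2)** A nonempty definable set $S$ satisfies $\dim(\overline S\setminus S)<\dim S$. Also, $\dim S<d$ if and only if every projection of $S$ to $d$ coordinates has empty interior.
* **(O3)** Fix $q,d\ge1$ and a definable family of subsets of $[-1,1]^n$. Each member of dimension at most $d$ is covered by the images of $O(1)$ maps $(0,1)^d\to\mathbb R^n$ of $C^q$ norm $O(1)$. The bounds are uniform over the family.

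A semialgebraic set has *complexity at most $D$* if it is a Boolean combination of at most $D$ polynomial sign conditions of degree at most $D$. Such subsets of $\mathbb R^n$ form one definable family.

**Lemma 4.** *Fix a definable family of subsets of $\mathbb R^n$, an integer $1\le d\le n$, and $\delta>0$. There is $\kappa>0$ with the following property for all large $T$. If a member $Z\subset[-T,T]^n$ has dimension less than $d$, then the integer points within distance $T^{-\kappa}$ of $Z$ lie on $O(T^\delta)$ real algebraic sets of dimension less than $d$ and bounded complexity.*

*Proof.* It suffices to treat $n=d$. Indeed, apply that case with $\delta/\binom nd$ to each projection to $d$ coordinates, intersect the resulting cylinders, and use (O2). The case $n=d=1$ follows from (O1), so let $n=d\ge2$.

For an integer $D$, put $Q=\binom{D+d}d$ and $q=\lfloor(Q/2)^{1/(d-1)}\rfloor$. Since $q\gg_d D^{d/(d-1)}$, we can fix $D$ with $3D(d-1)/q\le\delta$. Put $\kappa=3D$ and $\rho=T^{-3D/q}$.

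Cover $T^{-1}Z$ by the images of $C^q$ maps $\psi$ as in (O3). Divide their domain $(0,1)^{d-1}$ into $O(\rho^{1-d})=O(T^\delta)$ cubes of side at most $\rho$. Each integer point $p$ in question satisfies $|p/T-\psi(u)|\le\rho^q$ for some $\psi$ and $u$.

Take $Q$ such points $p_1,\dots,p_Q$ belonging to the same map and the same cube. Consider the square matrix $\big((p_j/T)^\beta\big)$, where $\beta$ runs over the multi-indices of total degree at most $D$. Expand each $\psi^\beta$ by Taylor's formula to degree $q-1$ on the cube. There are at most $q^{d-1}\le Q/2$ Taylor monomials. So the matrix is a bounded matrix of rank at most $Q/2$, plus an error $O(\rho^q)$. Its determinant is therefore $O(\rho^{qQ/2})$.

It follows that the integer $\det(p_j^\beta)$ is $O(T^{DQ-3DQ/2})$, so it vanishes for large $T$. Since all these determinants vanish, the points belonging to one map and one cube lie on a hypersurface of degree at most $D$. ∎

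**Proposition 5.** *Fix a definable family of subsets of $\mathbb R^n$ and $\varepsilon>0$. Let $\pi$ be the projection to the first $r$ coordinates. There is $\kappa>0$ with the following property for all large $T$. If a member $X\subset[-T,T]^n$ satisfies $\#\pi(X\cap\mathbb Z^n)>T^\varepsilon$, then there are an open interval $\Omega$ of length $T^{-\kappa}$, an index $i\le r$, and a real analytic semialgebraic map $\gamma:\Omega\to X$ of bounded complexity with $\gamma_i(t)=t$.*

*Proof.* Put $\delta=\varepsilon/(2n)$. Let $V$ be a real algebraic set of bounded complexity and dimension at most $d$, where $d\ge1$. We claim that at least one of the following holds:

- an arc as in the statement exists;
- apart from a set with $O(1)$ images under $\pi$, the integer points of $X\cap V$ lie on $O(T^\delta)$ algebraic sets of bounded complexity and dimension less than $d$.

Starting from $V=\mathbb R^n$ and iterating the claim $n$ times gives either an arc or $\#\pi(X\cap\mathbb Z^n)=O(T^{n\delta})$. So the claim implies the proposition.

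Let $Z$ be the boundary of $X\cap V$ relative to $V$. Applying (O2) to $X\cap V$ and $V\setminus X$ gives $\dim Z<d$. These sets $Z$ lie in a definable family. Lemma 4 thus handles the integer points within distance $T^{-\kappa_1}$ of $Z$, for a suitable $\kappa_1$. The remaining points lie in
$$Y=\{p\in X\cap V:\operatorname{dist}(p,Z)>T^{-\kappa_1}\},$$
which has $O(1)$ connected components. If no component contains two integer points with different projections, the second alternative holds.

Otherwise, for some $i\le r$, the $i$-th coordinates of the points of $Y$ cover an interval of length $1$. Cover $[-T,T]^n$ by $O(T^{n(\kappa_1+1)})$ closed cubes of side $T^{-\kappa_1}$. The intersection of $V$ with each cube has $O(1)$ connected components, each semialgebraic of bounded complexity. A component $\Gamma$ that meets $Y$ cannot meet $Z$. Being connected, it is contained in $X$.

For one such $\Gamma$, the $i$-th coordinate ranges over an interval of length $\gg T^{-n(\kappa_1+1)}$. Semialgebraic choice gives a section of bounded complexity over this interval, and the section is analytic outside $O(1)$ points. Restricting to a subinterval gives the arc, for a sufficiently large fixed $\kappa$. ∎

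**Lemma 6.** *Let $g_1,\dots,g_n$ be bounded smooth functions on an open interval $\Omega$ of finite length $L$, all belonging to a fixed definable family. There is $\tau\in\Omega$ such that*
$$|g_j^{(q)}(\tau)|\le C_qL^{-q}\sup_\Omega|g_j|\qquad\text{for all }j\le n,\ q\ge0.$$
*The constants $C_q$ depend only on $q$, $n$ and the family.*

*Proof.* Let $q\ge1$. By (O1), every set $\{|g_j^{(q)}|>c\}$ is a union of at most $B_q$ intervals, with $B_q$ independent of $c$. Put
$$\eta=\frac{L}{2^{q+1}nB_q},\qquad c=(2q/\eta)^q\sup|g_j|.$$
A $q$-th finite difference of $g_j$ with step $\eta/q$ has modulus at most $2^q\sup|g_j|$. It equals $(\eta/q)^qg_j^{(q)}(\xi)$ for an intermediate point $\xi$. Hence none of the intervals is longer than $\eta$. The union of these exceptional sets over all $j$ and $q\geq1$ has measure at most $L/2$. Choose $\tau$ outside it. ∎

## 3. Exact identities along algebraic curves

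We shall need to allow arbitrary constants of integration, so we describe $F(x_i)$ by differential equations:
$$L_{i0}=x_i,\qquad L_{i,j+1}'=\frac{L_{ij}'}{L_{ij}}\ \ (0\le j<m),\qquad\frac{M_{i\mu}'}{M_{i\mu}}=\sum_{j=0}^m\alpha_{\mu j}\frac{L_{ij}'}{L_{ij}},\qquad\frac{E_i'}{E_i}=\Phi_i'.\tag{4}$$
Here $\Phi_i=\sum_\mu c_\mu M_{i\mu}$. The next proof adapts the classical Wronskian proof of Borel's theorem on sums of exponentials.

**Proposition 7.** *Let $x_1,\dots,x_r,a_0,\dots,a_r$ be holomorphic germs at $s=0$ that are algebraic over $\mathbb C(s)$. Let $L_{ij},M_{i\mu},E_i$ be holomorphic germs that are nonzero at $0$ and satisfy (4). Let $I$ be the set of $i$ for which $x_i$ is nonconstant. If $a_0+\sum_{i=1}^ra_iE_i=0$, then $\sum_{i\in I}a_iE_i=0$.*

*Proof.* Let $\mathcal F=\mathbb C(s,x_1,\dots,x_r,a_0,\dots,a_r)$. For $i\notin I$, the germ $E_i$ is constant by (4). Hence $\sum_{i\in I}a_iE_i\in\mathcal F$.

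Suppose this sum is nonzero. Then $1$ is an $\mathcal F$-linear combination of the $E_i$ with $i\in I$. Take a shortest such combination and relabel it as
$$g_1+\dots+g_n=1,\qquad g_i=u_iE_i,\quad u_i\in\mathcal F\setminus\{0\}.$$
By minimality, $g_1,\dots,g_n$ are linearly independent over $\mathbb C$.

The field $\mathcal F$ is the function field of a compact Riemann surface. The nonconstant function $x_1$ has a pole $P$ on this surface, say of order $p$. Let $z$ be a local coordinate at $P$ and write $z=e^{-w}$. A half-plane $\operatorname{Re}w>R$ is then the universal cover of a punctured neighbourhood of $P$. We enlarge $R$ whenever necessary.

*Step 1: continuation.* We claim that the $L_{ij}$ continue analytically, along a common path on which they have no zeros, to zero-free functions on such a half-plane. We also claim that each of them has one of two forms there:

* (a) a nonzero function of $z$ that is meromorphic at $z=0$;
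* (b$_q$) $c\log_qw+O(1)$, where $c\ne0$, $q\ge0$, and the logarithms are principal.

We use induction on $j$, for all $i$ simultaneously. The function $L_{i0}=x_i$ has form (a). A function of either form has no zeros once $R$ is large. Extend the path into this smaller half-plane, and perturb it slightly to avoid the finitely many zeros of the $L_{ij}$ on it. This does not change the branches already obtained. Then $L_{i,j+1}$ continues along the path as a logarithm of $L_{ij}$ plus a constant.

If $L_{ij}$ has form (a), then $L_{i,j+1}$ has form (a) or (b$_0$), according as the order of $L_{ij}$ at $z=0$ is zero or not. If $L_{ij}$ has form (b$_q$), then $L_{i,j+1}$ has form (b$_{q+1}$). This proves both claims.

The $M_{i\mu}$ and $E_i$ now continue as well, and $E_i$ is a nonzero constant times $e^{\Phi_i}$. Since the exponents are real,
$$|M_{i\mu}|=C_{i\mu}\prod_j|L_{ij}|^{\alpha_{\mu j}}\qquad\text{with }C_{i\mu}>0.$$

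As $w\to+\infty$ along the real axis, we have $|L_{1j}(w)|\asymp\log_j(e^{pw})$ for each $j$. Hence $|M_{1\mu}(w)|\asymp M_\mu(e^{pw})$. One monomial dominates all the others, so $|\Phi_1(w)|\asymp\phi(e^{pw})$. By (2),
$$|\Phi_1(w)|/w\to\infty.\tag{5}$$

*Step 2: an upper bound.* Call a holomorphic function *tame* if it is $O(|w|^Ce^{C\operatorname{Re}w})$ on some right half-plane, for some $C$. Tame functions form a ring, which is closed under differentiation by Cauchy's estimate. By Step 1, the functions $L_{ij}^{\pm1}$, $M_{i\mu}$ and $\Phi_i$ are tame. So are the $u_i^{\pm1}$.

Taking derivatives with respect to $w$, it follows that $g_i'/g_i=u_i'/u_i+\Phi_i'$ is tame. By induction, so is every $g_i^{(q)}/g_i$. Differentiating $\sum g_i=1$ gives the linear system
$$\sum_{i=1}^n\frac{g_i^{(q)}}{g_i}\,g_i=\begin{cases}1&(q=0),\\0&(1\le q<n).\end{cases}$$
Its determinant is the Wronskian of the $g_i$ divided by $\prod g_i$, so it is not identically zero. By Cramer's rule, $e^{\Phi_1}=G_1/G_2$ with $G_1,G_2$ tame and not identically zero.

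After dividing both by $w^Ce^{Cw}$, we may assume that $G_1,G_2$ are bounded. They have the same zeros, with multiplicity. Divide out their common Blaschke product (F. Riesz's factorisation theorem) and multiply by a small constant. We may thus assume $0<|G_1|,|G_2|<1$.

Now $-\log G_1$ and $-\log G_2$ are holomorphic on a half-plane and have positive real part. By the Schwarz lemma, they are $O(w)$ as $w\to+\infty$ along the real axis. Thus $\Phi_1(w)=O(w)$, contradicting (5). ∎

## 4. Proof of Theorem 3

Suppose the theorem fails for some $r,A,\varepsilon$. Then for each positive integer $\nu$ there are $N=N_\nu\ge\nu$ and $b=b_\nu$ that violate it with $\lambda=\nu$.

Put $T=N^A$. Let $X$ be the set of points $(x_1,\dots,x_r,a_0,\dots,a_r)\in[-T,T]^{2r+1}$ such that $t_0\le x_i\le N$ and $|a_i|\ge1$ for $1\le i\le r$, and
$$\Big|a_0+\sum_{i=1}^r\frac{a_iF(x_i)}b\Big|\le N^{-\nu},\qquad T^{-1}\le\Big|\sum_{i\in I}\frac{a_iF(x_i)}b\Big|\le T\quad(\emptyset\ne I\subset\{1,\dots,r\}).\tag{6}$$
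These sets belong to a single definable family, because $N$, $T$, $b$ and $N^{-\nu}$ can be treated as independent real parameters. The integer points of $X$ have more than $T^{\varepsilon/A}$ projections to the $x$-coordinates.

For large $\nu$, Proposition 5 therefore gives an arc $(x(t),a(t))$ in $X$. It is defined on an interval of length $T^{-\kappa}$, with $\kappa$ **independent of $\nu$**. After passing to a subsequence and relabelling, we may assume $x_1(t)=t$.

Apply Lemma 6 to the coordinates of the arc and to
$$G(t)=a_0(t)+\sum_ia_i(t)F(x_i(t))/b.$$
Regard all functions as germs in $s=t-\tau$, where $\tau$ is the point given by the lemma. For every $q\geq0$,
$$|x_i^{(q)}(0)|,\ |a_i^{(q)}(0)|\le C_qT^{1+\kappa q},\qquad|G^{(q)}(0)|\le C_qT^{\kappa q}N^{-\nu}.\tag{7}$$

We take a limit in Robinson's asymptotic field, defined as follows. Fix a nonprincipal ultrafilter on the indices $\nu$; "almost all" refers to this ultrafilter. Let $\mathcal O$ be the ring of real sequences such that, for some $C$, $|u_\nu|\le N_\nu^C$ for almost all $\nu$. Let $\mathfrak m$ be the ideal of sequences such that, for each $C$, $|u_\nu|\le N_\nu^{-C}$ for almost all $\nu$. Then $K=\mathcal O/\mathfrak m$ is a field containing $\mathbb R$.

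Call a sequence of germs $g$ *moderate* if each of its Taylor coefficients lies in $\mathcal O$. Reduction modulo $\mathfrak m$ sends a moderate $g$ to a series $\bar g\in K[[s]]$. It respects sums, products and derivatives. By (7), the $x_i$ and $a_i$ are moderate, and $\bar G=0$.

Put
$$L_{ij}=\log_jx_i,\qquad M_{i\mu}=M_\mu(x_i),\qquad E_i=F(x_i)/b.$$
These germs satisfy (4). By (3) and (6), their values at $0$ have modulus between $N^{-C}$ and $N^C$ for a fixed $C$. Differentiating (4) repeatedly shows that they are moderate. Their reductions have nonzero constant terms and satisfy (4). Moreover $\bar x_1'=1$, and
$$\bar a_0+\sum_{i=1}^r\bar a_i\bar E_i=0,\qquad\sum_{i\in I}\bar a_i\bar E_i\ne0\quad(I\ne\emptyset).\tag{8}$$
The subsums are nonzero because their constant terms are nonzero, by (6).

Each coordinate of the arc satisfies a nonzero polynomial equation $P_\nu(s,y)=0$ of bounded degree. Normalise $P_\nu$ so that its largest coefficient has modulus $1$. Its reduction is then nonzero. So $\bar x_i$ and $\bar a_i$ are algebraic over $K(s)$.

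Let $K_0\subset\mathbb R$ be the field generated by the $c_\mu$ and the $\alpha_{\mu j}$. The coefficients of all our reduced series generate a countable extension of $K_0$. Embed this extension in $\mathbb C$, fixing $K_0$. We obtain complex formal power series with all the properties just listed.

Algebraic power series over $\mathbb C$ converge, so the images of $\bar x_i$ and $\bar a_i$ converge. The remaining series then converge by (4). Proposition 7 applies, and its index set $I$ contains $1$. This contradicts (8). ∎

## 5. Counting all solutions

Let $(n_k)$ be admissible. Fix $r\ge1$ and $A\ge2$. For real $b$, we consider integer solutions of
$$\Big|\sum_{i=1}^ra_in_{k_i}-b\Big|\le1,\qquad1\le|a_i|\le N^A,\qquad k_1,\dots,k_r\in[1,N]\ \text{distinct}.\tag{9}$$
All estimates in this section are uniform in $b$. For a set $J$ of indices, write $k_J=(k_i)_{i\in J}$.

**Lemma 8.** *Fix $\Lambda\ge2$ and $\varepsilon>0$. For large $N$, and for nonempty $J\subset\{1,\dots,r\}$, there are sets $\mathcal A_J(b)$ and $\mathcal B_J$, independent of $a$, with*
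$$\#\mathcal A_J(b)\ll N^\varepsilon,\qquad\#\mathcal B_J\ll N^{1+\varepsilon},$$
*such that every solution of (9) satisfies one of the following for some $J$:*

* **(I)** $k_J\in\mathcal A_J(b)$.
* **(II)** *$|J|\ge2$, $k_J\in\mathcal B_J\subset[t_0,N]^J$, and $\big|\sum_{i\in J}a_iF(k_i)\big|\le N^{-\Lambda}\min_{i\in J}F(k_i)$.*

*Proof.* Solutions with some $k_i\le N^\varepsilon$ fall under (I) with $J=\{i\}$. Assume from now on that all $k_i>N^\varepsilon$.

Put $z_0=-b$, $z_i=a_iF(k_i)$ and $Y=\max_{0\le i\le r}|z_i|$. Then $\sum_{i=0}^rz_i=O(N^{A+B})$. By (2), $Y\ge F(N^\varepsilon)$ exceeds every fixed power of $N$ once $N$ is large.

Define $A_0=1$ and $A_{j+1}=A_j+A+\Lambda+\lambda_j$. Here $\lambda_j>0$ is a value of $\lambda$ in Theorem 3 that works for the parameters $A_j+A+1$ and $\varepsilon$, and for all tuple lengths up to $r$.

There are fewer than $2^{r+1}$ nonempty subsums of $z_0,\dots,z_r$. So for some $0\le j<2^{r+1}$, none of them has modulus in $(N^{-A_{j+1}}Y,\,N^{-A_j}Y]$. Call a subsum *small* or *large* according as its modulus lies below or above this interval.

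At least one individual term is large. The sum of all the large terms has modulus at most
$$rN^{-A_{j+1}}Y+O(N^{A+B})\le N^{-A_j}Y,$$
so it is small. Let $J^*$ be a minimal nonempty set of indices of large terms whose sum is small. Then $|J^*|\ge2$, and all its proper nonempty subsums are large.

Let $i_0=\min J^*$. Put $b^*=b$ if $i_0=0$, and $b^*=F(k_{i_0})$ otherwise. Then $z_{i_0}/b^*$ is an integer of modulus at most $N^A$, and $N^{-A_j-A}Y\le|b^*|\le Y$. Hence
$$\Big|\sum_{i\in J^*}z_i\Big|\le N^{-\lambda_j}|b^*|,\qquad N^{-A_j}|b^*|\le\Big|\sum_{i\in I}z_i\Big|\le rN^{A_j+A}|b^*|$$
for all nonempty $I\subset J^*\setminus\{i_0\}$. By Theorem 3, the tuple $k_{J^*\setminus\{i_0\}}$ lies in a set of size at most $N^\varepsilon$ determined by $N$, $j$ and $b^*$.

If $i_0=0$, this gives (I) with $J=J^*\setminus\{0\}$. Otherwise there are at most $N$ choices of $k_{i_0}$, and we obtain (II) with $J=J^*$. The inequality in (II) holds because $F(k_i)\ge N^{-A_j-A}Y$ for $i\in J$. ∎

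Pairs need a further saving, which comes from Jarník's convexity argument.

**Lemma 9.** *If $\Lambda$ is large enough, then uniformly in $u\in\mathbb R$ there are $O(N^{2/3})$ integer pairs $t_0\le k<l\le N$ with $|\phi(l)-\phi(k)-u|\le2N^{-\Lambda}$.*

*Proof.* Let $N$ be large and suppose a solution exists. By (3), $u\ge1/(2N)$. Put $y(t)=\phi^{-1}(\phi(t)+u)$. This function is increasing, and $y(t)-t\ge u$. By (3), every solution satisfies $y(k)\le2N$ and $l=y(k)+O(N^{1-\Lambda})$. In particular, $l$ is a nondecreasing function of $k$.

Differentiation gives
$$y''(t)=\frac{\phi'(t)^2}{\phi'(y(t))}\big(h(t)-h(y(t))\big).$$
By (3), between $t_0$ and the largest $k$ that occurs, $y''$ has constant sign and $|y''|\gg N^{-C_0-3}$.

Take $\Lambda>C_0+4$. Replacing $y(k)$ by $l$ then does not change the sign of any second divided difference. So the solutions are the vertices of a strictly convex or strictly concave polygonal path. Its edge vectors are distinct elements of $\mathbb Z_{\ge0}^2$, and the sum of all their coordinates is at most $2N$. For $n$ distinct such vectors, that sum is $\gg n^{3/2}$. Hence $n\ll N^{2/3}$. ∎

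**Proposition 10.** *Let $\varepsilon>0$.*

*(a) For each coefficient vector $a$, the number of $k$ satisfying (9) is $O(N^{r/3+\varepsilon})$, uniformly in $a$.*

*(b) Let $N\le H\le N^A$ and $\sigma\in\mathbb Z$. The number of pairs $(a,k)$ satisfying (9), with $|a_i|\le H$ and $\sum a_i=\sigma$, is $O(N^\varepsilon H^{r-1})$, uniformly in $H$ and $\sigma$.*

*Proof.* We use induction on $r$, for all $\varepsilon$ simultaneously. Apply Lemma 8 with $\Lambda$ as in Lemma 9. Fix the alternative and the set $J$, and put $s=|J|$. Once $(a_J,k_J)$ is chosen, the remaining variables satisfy a problem of the same kind, with new values of $b$ and $\sigma$.

(a) It suffices to show that $k_J$ has $O(N^{s/3+\varepsilon})$ possible values. This is immediate in case (I), and in case (II) when $s\ge3$. In case (II) with $J=\{i,j\}$, we have
$$\big|\phi(k_i)-\phi(k_j)-\log|a_j/a_i|\big|\le2N^{-\Lambda},$$
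so Lemma 9 applies.

(b) Suppose first that $s<r$. In case (I), there are $O(N^\varepsilon H^s)$ choices of $(a_J,k_J)$. In case (II), the tuple $k_J$ and all but one entry of $a_J$ determine the last entry. This gives $O(N^{1+\varepsilon}H^{s-1})=O(N^\varepsilon H^s)$ choices. In either case the induction hypothesis finishes the count.

Now suppose that $s=r$. In case (I), the condition $\sum a_i=\sigma$ leaves $O(N^\varepsilon H^{r-1})$ choices.

In case (II), we claim that $k$ and $a_3,\dots,a_r$ determine $a_1,a_2$. Two possibilities differ by $(d,-d)$ for an integer $d$, and
$$|d|\,|F(k_1)-F(k_2)|\le2N^{-\Lambda}\min(F(k_1),F(k_2)).$$
But (3) gives $|F(k_1)-F(k_2)|\ge N^{-1}\min(F(k_1),F(k_2))$, so $d=0$. The count is therefore $O(N^{1+\varepsilon}H^{r-2})=O(N^\varepsilon H^{r-1})$. ∎

## 6. Proof of Theorem 1

Put $H=N^{r^2}$ and $g(x)=\sum_{0<|j|\le H}\hat f(j)e(jx)$. Since $\hat f(j)=O(1/|j|)$, the Hausdorff–Young inequality gives
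$$\|f-g\|_r\ll H^{-1/r}=N^{-r}.$$
The maps $x\mapsto n_kx+\theta_k$ preserve Lebesgue measure modulo $1$. So replacing $f$ by $g$ changes both $S_N$ and $\sum f(U_k)$ by $O(N^{1-r})$ in $L^r$. Both sums have $L^r$ norm $O(N)$, so their $r$-th moments change by $O(1)$. We may therefore work with $g$.

After this replacement, $\int_0^1S_N^r$ equals
$$\sum_{0<|j_1|,\dots,|j_r|\le H}\hat f(j_1)\cdots\hat f(j_r)\sum_{\substack{k_1,\dots,k_r\le N\\ \sum_i j_in_{k_i}=0}}e\Big(\sum_ij_i\theta_{k_i}\Big).$$
Fix $j_1,\dots,j_r$. Partition the positions $1,\dots,r$ into blocks according to the value of $k_i$. Call a block *balanced* if the sum of its $j_i$ is zero.

If all blocks are balanced, the equation $\sum j_in_{k_i}=0$ holds automatically and the phase factor is $1$. These terms add up to exactly $\mathbb E\big(\sum g(U_k)\big)^r$.

Now fix a partition with $s\ge1$ unbalanced blocks. There are no solutions with $s=1$, because $n_k\ne0$. Let $s\ge2$. Proposition 10(a), with $A=r^2+1$, gives $O(N^{s/3+\varepsilon})$ choices for the values of $k$ on the unbalanced blocks. Each balanced block has at least two positions, so there are at most $(r-s)/2$ balanced blocks. The total number of tuples is therefore
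$$\ll N^{s/3+(r-s)/2+\varepsilon}=N^{r/2-s/6+\varepsilon}\le N^{r/2-1/3+\varepsilon}.$$

Summing over the $j_i$ costs a factor $\big(\sum_{0<|j|\le H}|\hat f(j)|\big)^r\ll(\log N)^r$. Since $\varepsilon$ is arbitrary, the moment estimate follows.

The variables $f(U_k)$ are independent, identically distributed, bounded and centred. So the moments of $N^{-1/2}\sum f(U_k)$ converge to those of $\mathcal N(0,\|f\|_2^2)$. The same is then true of $N^{-1/2}S_N$, and the method of moments gives convergence in distribution. ∎

## 7. Proof of Theorem 2

We use the variance method of Rudnick and Sarnak [RS]. Fix $\ell\ge2$ and $\psi\in C_c^\infty(\mathbb R^{\ell-1})$, and put $\varepsilon=1/(8\ell)$. Poisson summation gives
$$R_N(\psi,x)=N^{-\ell}\sum_{\xi\in\mathbb Z^{\ell-1}}\hat\psi(\xi/N)\sum_{\substack{k_1,\dots,k_\ell\le N\\ \text{distinct}}}e\Big(x\sum_{i=1}^\ell a_in_{k_i}\Big).$$
Here $a_i=\xi_i-\xi_{i-1}$ and $\xi_0=\xi_\ell=0$. The map $\xi\mapsto a$ is a bijection onto the integer vectors with sum zero.

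The term $\xi=0$ contributes $\int\psi+O(1/N)$. The terms with $|\xi|>N^{1+\varepsilon}$ contribute $O(1/N)$, uniformly in $x$. Let $D_N(x)$ be the sum of the remaining terms.

Given a bounded interval, choose an integrable $\omega\ge0$ with $\omega\ge1$ on that interval and with $\hat\omega$ supported in $[-1,1]$. Then
$$\int|D_N|^2\omega\ll N^{-2\ell}\,W,$$
where $W$ counts the quadruples $(a,k,a',k')$ satisfying
$$\Big|\sum_ia_in_{k_i}-\sum_ia_i'n_{k_i'}\Big|\le1.$$
In this count, $a$ and $a'$ are nonzero integer vectors with sum zero and entries of modulus at most $2N^{1+\varepsilon}$. Each of $k,k'$ has distinct entries in $[1,N]$.

Put $H=4N^{1+\varepsilon}$. Fix the pattern of coincidences between $k$ and $k'$, and suppose they have $c$ common values. Collecting terms gives $2\ell-c$ distinct indices. Their coefficients have sum zero and modulus at most $H$. Fix which of these coefficients are nonzero, and let $s$ be their number.

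* Suppose $s\ge1$. Proposition 10(b) gives $O(N^\varepsilon H^{s-1})$ choices for the nonzero coefficients and their indices. The other indices have at most $N^{2\ell-c-s}$ choices. There are $O(H^c)$ ways to recover $(a,a')$.
* Suppose $s=0$. Then $a$ is supported on the $c$ common positions and determines $a'$. Since $a$ is nonzero with sum zero, we have $c\ge2$, and $a$ has $O(H^{c-1})$ choices. The indices have at most $N^{2\ell-c}$ choices.

In both cases the count is $O(N^\varepsilon H^{2\ell-1})$. Therefore
$$\int|D_N|^2\omega\ll N^{-1+2\ell\varepsilon}=N^{-3/4}.$$
This is summable along $N=j^2$. Hence $R_{j^2}(\psi,x)\to\int\psi$ for almost every $x$.

Finally, let $\mathcal Q$ be a box with rational vertices and let $\eta>0$ be rational. Choose nonnegative $\psi^\pm\in C_c^\infty$ with $\int(\psi^+-\psi^-)<\eta$ such that
$$\psi^-(\rho v)\le1_{\mathcal Q}(v)\le\psi^+(\rho v)$$
for all $v$ and all $\rho$ sufficiently close to $1$. For large $j$ and $j^2\le N\le(j+1)^2$,
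$$j^2R_{j^2}(\psi^-,x)\le N R_N(1_{\mathcal Q},x)\le(j+1)^2R_{(j+1)^2}(\psi^+,x).$$
There are only countably many triples $(\ell,\mathcal Q,\eta)$. So for almost every $x$ the conclusion holds for all rational boxes, and by monotonicity for all bounded boxes. ∎
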